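\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{The Approximation Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\gt}{\mathbin{\hat\otimes}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{$K$-theory and uniformly bounded representations of exact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for every countable exact group whose trivial representation can be reached from the regular representation by forming extensions, subquotients and limits of uniformly bounded representations. These groups include hyperbolic groups and discrete subgroups of rank one Lie groups. They form a class which is closed under group extensions, actions on finite dimensional CAT(0) cube complexes, and measure equivalence. In particular we obtain a short proof of Lafforgue's theorem, and we establish the conjecture for every group measure equivalent to an iterated extension or amalgam of hyperbolic and amenable groups.
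\end{abstract}

\maketitle

\section{Introduction}

Pimsner and Voiculescu computed the $K$-theory of reduced crossed products by free groups \cite{PV}, and Pimsner extended this to all groups acting on trees \cite{Pimsner}. Brodzki, Niblo and Wright \cite{BNW} obtained such calculations for group $C^*$-algebras from the partial translation algebra of an almost invariant subset, and pointed to CAT(0) cube complexes as the next source of examples. The general form of the problem is the Baum--Connes conjecture with coefficients, which asks that the assembly map
\[
K^{\mathrm{top}}_*(\Gamma,A)\to K_*(A\rtimes_r\Gamma)
\]
be an isomorphism for every separable $\Gamma$-$C^*$-algebra $A$. This holds for a-T-menable groups \cite{HK} and for hyperbolic groups \cite{Lafforgue}, and it passes through actions on trees and certain extensions \cite{OO1,OO2}. It is false in general \cite{HLS,OpenAI}, but we know of no counterexample among exact groups. Here we give a criterion for exact groups in terms of their representation theory.

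All groups will be countable and discrete. By a \emph{representation} $\pi$ we mean a uniformly bounded representation on a separable Hilbert space $H_\pi$. We write $H_\pi'$ for the dual space, $T'$ for the transpose of an operator $T$, and $\pi'(g)=\pi(g^{-1})'$ for the contragredient. The \emph{orbit norm} of $\xi\in H_\pi$ is
\[
\|\xi\|_\pi=\sup_{g\in\Gamma}\|\pi(g)\xi\|.
\]

\begin{definition}\label{limit}
A representation $\pi$ is a \emph{limit} of representations $\sigma_n$ if there are linear maps $S_n\colon H_\pi\to H_{\sigma_n}$ and $T_n\colon H'_\pi\to H'_{\sigma_n}$, uniformly bounded for the orbit norms, such that for all $g\in\Gamma$, $\xi\in H_\pi$ and $\eta\in H'_\pi$ we have $\ip{T_n\eta,S_n\xi}\to\ip{\eta,\xi}$ and
\[
\|\sigma_n(g)S_n\xi-S_n\pi(g)\xi\|_{\sigma_n}\to0,\qquad
\|\sigma'_n(g)T_n\eta-T_n\pi'(g)\eta\|_{\sigma'_n}\to0.
\]
\end{definition}

\begin{definition}\label{tempered}
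The \emph{quasi-tempered} representations of $\Gamma$ form the smallest class which contains the regular representation $\lambda$, and which contains $\pi$ in each of the following cases.
\begin{enumerate}
\item[(R1)] There is a closed invariant subspace of $H_\pi$ for which the subrepresentation and the quotient both lie in the class.
\item[(R2)] For some $\sigma$ in the class there is a bounded intertwiner $H_\pi\to H_\sigma$ which is injective, or one $H_\sigma\to H_\pi$ with dense range.
\item[(R3)] The representation $\pi$ is a limit of representations in the class.
\end{enumerate}
The group $\Gamma$ is \emph{quasi-amenable} if its trivial representation is quasi-tempered.
\end{definition}

An amenable group is quasi-amenable by a single application of (R3). In general the rules may be applied transfinitely often, with new bounds at each stage. In this respect the definition resembles the approximation property of Haagerup and Kraus \cite{HKr} more than it does weak amenability.

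The principal result of the paper is the following.

\begin{maintheorem}
Every exact quasi-amenable group satisfies the Baum--Connes conjecture with coefficients.
\end{maintheorem}

Its scope is described by a second theorem.

\begin{theorem}\label{class}
The class $\mathfrak Q$ of exact quasi-amenable groups has the following properties.
\begin{enumerate}
\item It is closed under subgroups, increasing unions, extensions and measure equivalence. An exact group with a co-amenable subgroup in $\mathfrak Q$ lies in $\mathfrak Q$.
\item It contains every group acting on a finite dimensional CAT(0) cube complex with vertex stabilisers in $\mathfrak Q$.
\item It contains all hyperbolic groups, all groups with Cowling--Haagerup constant $1$, and all $M_4$-weakly amenable groups.
\item It contains every exact group which has the approximation property with respect to uniformly bounded representations, in the sense of Appendix \ref{AP}.
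\end{enumerate}
\end{theorem}

These statements relate to earlier work as follows.

\begin{enumerate}
\item \emph{Lafforgue's theorem}: Part (3) gives a new proof of the main result of \cite{Lafforgue}. The geometric input is Ozawa's proof that hyperbolic groups are weakly amenable \cite{Oz3}.

\item \emph{Rank one Lie groups}: Julg proposed using uniformly bounded representations to prove the conjecture with coefficients for $Sp(n,1)$, see \cite{Julg}. Part (3) proves it for all discrete subgroups of finite products of connected rank one simple Lie groups with finite centre. These include the non-uniform lattices in $Sp(n,1)$ and $F_{4(-20)}$.

\item \emph{Trees and cube complexes}: Part (2) is a higher dimensional counterpart of \cite{Pimsner,OO1} for stabilisers in $\mathfrak Q$. In contrast with \cite{BGHN}, the action need not be proper and the complex need not be locally finite.

\item \emph{Measure equivalence}: The operations in parts (1) and (2) can be combined in any order. For example, the conjecture holds for every group measure equivalent to an iterated extension or amalgam of hyperbolic and amenable groups. Such groups need be neither a-T-menable nor weakly amenable, as $\Z^2\rtimes SL_2(\Z)$ already shows.
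\end{enumerate}

We do not prove the conjecture for all weakly amenable groups. Nor do we reach higher rank lattices, where strong property (T) obstructs arguments of this kind \cite{Lafforgue2}.

The proof is by contradiction. Given a non-zero obstruction class, we ask which representations can be adjoined to the coefficients as Clifford generators without killing the class. The trivial representation cannot, and we show that every quasi-tempered representation can. The main tool is a non-self-adjoint version of the algebra of Higson, Kasparov and Trout \cite{HKT}. We build it from tensor powers, following the mean field and central limit constructions of \cite{Stormer,GVV}, and we apply to it a form of Atiyah's rotation trick \cite{Atiyah}.

\section{The obstruction group for operator algebras}

Until the end of Section \ref{fields} we fix an exact group $\Gamma$. In this section we reduce the conjecture to the vanishing of a functor which is defined for non-self-adjoint coefficients. All gradings are by $\Z/2$. We write $[a,b]$ for the graded commutator and $\gt$ for the graded spatial tensor product.

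We use Van Daele's $K$-theory for graded Banach algebras \cite{vD}. Grade $M_{2k}$ by the decomposition $\C^k\oplus\C^k$ and let $e$ be the odd involution exchanging the summands. For unital $A$ the elements of $DK(A)$ are homotopy classes $[q]$ of odd $q\in M_{2k}\gt A$ with $q^2=1$, stabilised by adding copies of $e$, and $[e]=0$. The functor $DK$ extends to non-unital algebras and is homotopy invariant, half exact and split exact. It commutes with closures of increasing unions, and it takes corner embeddings $A\to A\gt M_{2k}$ to isomorphisms. On trivially graded algebras it is $K_1$.

An odd element $q$ with $\|q^2-1\|<1$ will be called a \emph{near involution}; it stands for the involution $q(q^2)^{-1/2}$. Suppose that near involutions $q,q_0$ agree modulo a closed graded ideal $I$ of $A$. The double algebra $\{(a,b)\in A\oplus A\mid a-b\in I\}$ is a split extension of $A$ by $I$, so the difference $[(q,q_0)]-[(q_0,q_0)]$ defines a \emph{relative class}
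\[
[q:q_0]\in DK(I).
\]
This class is natural in $(A,I)$ and invariant under homotopies of pairs. It vanishes when $q=q_0$, and its image in $DK(A)$ is $[q]-[q_0]$.

A \emph{coefficient algebra} is a closed unital subalgebra $B$ of a graded $\Gamma$-$C^*$-algebra $\mathcal B$, invariant under $\Gamma$ and the grading. We define $B\rtimes_r\Gamma$ as the closure of $C_c(\Gamma,B)$ in $\mathcal B\rtimes_r\Gamma$, and likewise for non-unital subalgebras. The norm of $\sum b_gg$ is that of the matrix $(h^{-1}\cdot b_{hk^{-1}})_{h,k\in\Gamma}$, so equivariant completely bounded homomorphisms induce bounded homomorphisms of crossed products. A \emph{morphism} of coefficient algebras is a unital, graded, equivariant, completely contractive homomorphism.

Since $\Gamma$ is exact, it has an affine amenable action on a compact convex metrisable space $X$, see \cite{Oz1,Higson}. Let $\Sigma$ be the unreduced suspension of $X$ and let $\infty$ be one of its two poles. Put
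\[
\cC(B)=C(\Sigma,B)\rtimes_r\Gamma,\qquad
\sK(B)=DK\bigl(C_0(\Sigma\setminus\{\infty\},B)\rtimes_r\Gamma\bigr).
\]
Evaluation at $\infty$ is split by the constant functions, so $\sK(B)$ is a natural direct summand of $DK(\cC(B))$.

\begin{proposition}\label{reduction}
If $\sK(B)=0$ for every coefficient algebra $B$, then $\Gamma$ satisfies the Baum--Connes conjecture with coefficients.
\end{proposition}

\begin{proof}
We follow Higson \cite{Higson}. For a separable $\Gamma$-$C^*$-algebra $A$, the inclusion $A\to C(X,A)$ induces an isomorphism on $K_*^{\mathrm{top}}(\Gamma,\,\cdot\,)$ by \cite{Higson}. The assembly map for $C(X,A)$ is an isomorphism by Tu's theorem \cite{Tu}. It therefore suffices to show that the reduced crossed product of the mapping cone $C_0(\Sigma\setminus\{\infty\},A)$ has trivial $K$-theory. Its $K_1$-group is $\sK(A)$, which is a summand of $\sK(A^+)=0$. For $K_0$ we replace $A$ by its suspension.
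\end{proof}

We say that $x\in\sK(B)$ \emph{survives} under a morphism if its image is non-zero. Fix a free ultrafilter $\omega$ on $\mathbb N$.

\begin{lemma}\label{ultra}
If $x$ survives under each of the morphisms $f_n\colon B\to B_n$, then it survives under $B\to\prod_\omega B_n$.
\end{lemma}

\begin{proof}
Let $\mathcal B_n\supset B_n$ be the ambient $C^*$-algebras and let $\mathcal J\subset\prod\mathcal B_n$ be the ideal of $\omega$-null sequences. The $*$-homomorphism $\cC(\prod\mathcal B_n)\to\prod_\omega\cC(\mathcal B_n)$ vanishes on $\cC(\mathcal J)$. By exactness of $\Gamma$ it factors through $\cC(\prod_\omega\mathcal B_n)$, and so we obtain a contraction $\cC(\prod_\omega B_n)\to\prod_\omega\cC(B_n)$.

Suppose that $x=[q]$ does not survive. After stabilising, the image of $q$ is joined to $e$ by a piecewise linear path of near involutions over $\prod_\omega\cC(B_n)$. Lifting its finitely many vertices, we obtain such a path from $f_n(q)$ to $e$ for $\omega$-almost all $n$. This is a contradiction.
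\end{proof}

For a representation $\pi$ let $V_\pi=H_\pi\oplus H_\pi'$. We write the action $\pi\oplus\pi'$ as $v\mapsto gv$, and its orbit norm as $\|v\|_\pi$. The action preserves the symmetric bilinear form
\[
\beta((\xi_1,\eta_1),(\xi_2,\eta_2))=\ip{\eta_1,\xi_2}+\ip{\eta_2,\xi_1}.
\]
There is an isometric conjugation $v\mapsto\bar v$ such that $\beta(v,w)$ is the inner product of $v$ with $\bar w$. It is equivariant when $\pi$ is unitary.

\begin{definition}
Let $B\to E$ be a morphism. A \emph{$\pi$-field} in $E$ is a bounded equivariant linear map $c$ from $V_\pi$ to the odd part of $E$, such that $c(v)^2=\beta(v,v)$ and $[c(v),b]=0$ for all $v\in V_\pi$ and all $b$ in the image of $B$.

The representation $\pi$ is \emph{inert} if, for every coefficient algebra $B$, every non-zero $x\in\sK(B)$ survives under some morphism $B\to E$ with a $\pi$-field in $E$.
\end{definition}

Applying the definition twice shows that a direct sum of two inert representations is inert. Also $\pi$ is inert if and only if $\pi'$ is.

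\begin{lemma}\label{trivial}
If the trivial representation is inert, then $\sK(B)=0$ for all $B$.
\end{lemma}

\begin{proof}
A field for the trivial representation provides an invariant odd involution $c$. It anticommutes with every odd involution $q$ over $\cC(B)$, so $q\cos\theta+c\sin\theta$ joins $q$ to $c$. The same holds for $e$, hence no class $[q]$ survives.
\end{proof}

Our task is thus to prove that quasi-tempered representations are inert.

\section{The mean field algebra for a uniformly bounded representation}\label{mean}

Fix a class $x\in\sK(B)$, a morphism $B\to E$ under which it survives, and a non-zero representation $\pi$. Write $V=V_\pi$ and let $\cE$ be the ambient $C^*$-algebra of $E$. In this section we construct a $\pi$-field of controlled norm, together with a relative class which detects $x$.

Let $L$ be an infinite dimensional graded Hilbert space with an odd self-adjoint unitary $F_L$, and fix an odd unit vector $l\in L$. Put
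\[
\cH=\C\Omega\oplus(V\otimes L),
\]
where $\Omega$ is an even unit vector, and let $p$ be the projection onto $\C\Omega$. Let $\rho$ be the representation of $\Gamma$ on $\cH$ which acts trivially on $\Omega$ and $L$. It commutes with $F=0\oplus(1\otimes F_L)$, and $F^2=1-p$. The algebra
\[
\cU=\cK(\cH)+\C1+\C F
\]
is preserved by $\operatorname{Ad}\rho$.

Let $E_n=E\gt\cU^{\gt n}$ with the diagonal action. To make this a coefficient algebra we give it the norms induced by the embedding
\[
E_n\to\ell^\infty\bigl(\Gamma,\cE\gt\mathcal B(\cH^{\gt n})\bigr),\qquad
a\mapsto\bigl((\mathrm{id}\otimes\operatorname{Ad}\rho(h)^{\otimes n})(a)\bigr)_{h\in\Gamma},
\]
where $\Gamma$ acts on the target by $(g\cdot f)(h)=(g\otimes\mathrm{id})f(hg)$. For each fixed $n$ this is a complete isomorphism onto its image, since $\rho$ is uniformly bounded.

\begin{lemma}\label{harmless}
The map $\sK(E)\to\sK(E_n)$ is injective.
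\end{lemma}

\begin{proof}
As $E_{n+1}$ is completely isomorphic to $(E_n)_1$, we may take $n=1$. The quotient $\cU/\cK(\cH)$ is the Clifford algebra on one generator, and it lifts equivariantly to the span of $1-p$ and $F$. So $\sK(E_1)$ is the direct sum of $\sK(E\gt\cK(\cH))$ and the image of this splitting. The map $b\mapsto b\otimes1$ is the orthogonal sum of $b\mapsto b\otimes p$ and a map which factors through the splitting. It is therefore enough to show that $b\mapsto b\otimes p$ induces an injection $\sK(E)\to\sK(E\gt\cK(\cH))$.

Conjugate the matrices defining the reduced norm by the bounded invertible diagonal matrix $(\rho(h))_{h\in\Gamma}$. This shows that $(b\otimes T)g\mapsto bg\otimes T\rho(g)$ extends to an isomorphism of Banach algebras
\[
\cC(E\gt\cK(\cH))\cong\cC(E)\gt\cK(\cH).
\]
Since $p\rho(g)=p$, our map becomes a corner embedding.
\end{proof}

For $v\in V$ define an odd operator $s(v)$ on $\cH$ by
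\[
s(v)\Omega=v\otimes l,\qquad s(v)(w\otimes l_1)=\beta(v,w)\ip{l_1,l}\Omega.
\]
Then $\|s(v)\|=\|v\|$, $s(v)^*=s(\bar v)$ and $\rho(g)s(v)\rho(g)^{-1}=s(gv)$.

For $T\in\mathcal B(\cH)$ let $T^{[n]}$ be the sum of the $n$ copies of $T$ acting on the factors of $\cH^{\gt n}$. We have $[S^{[n]},T^{[n]}]=[S,T]^{[n]}$. Taking $S=T^*$ shows that $\|T^{[n]}\|^2\leq2n\|T\|^2$ when $T$ is odd. Put $N=(1-p)^{[n]}=(F^{[n]})^2$ and $m=\sqrt n$, and define
\[
\psi_n(v)=n^{-1/2}s(v)^{[n]},\qquad D_n=F^{[n]}\max(m,N)^{-1/2},\qquad t_n=1-D_n^2.
\]
Thus $\|\psi_n(v)\|\leq2\|v\|$, the element $D_n$ is an odd invariant self-adjoint contraction, and $t_n=\max(1-N/m,0)$.

\begin{lemma}\label{relations}
The following operators on $\cH^{\gt n}$ tend to zero in norm, uniformly for unit vectors $v,w\in V$:
\[
[t_n,\psi_n(v)],\qquad
\bigl([\psi_n(v),\psi_n(w)]-2\beta(v,w)\bigr)t_n,\qquad
\bigl[[D_n,\psi_n(v)],\psi_n(w)\bigr]t_n.
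\]
\end{lemma}

\begin{proof}
The operator $\psi_n(v)$ is the sum of two operators of norm at most $2$ which change $N$ by $\pm1$. Hence the first expression is $O(1/m)$.

The operator $T=[s(v),s(w)]-2\beta(v,w)$ has norm at most $4$ and satisfies $T=(1-p)T(1-p)$. So $T^{[n]}$ commutes with $N$ and has norm at most $4m$ where $N\leq m$. The second expression equals $n^{-1}T^{[n]}t_n$, which is $O(m/n)$.

For the third, the double commutator is bounded, and $t_n\leq2/m$ where $N>m-2$. Where $N\leq m-2$ we may replace $D_n$ by $m^{-1/2}F^{[n]}$. The double commutator then becomes $m^{-1/2}n^{-1}[[F,s(v)],s(w)]^{[n]}$, which has norm at most $4m^{-1/2}$.
\end{proof}

Let $D$, $t$ and $\psi(v)$ be the corresponding elements of $\prod_\omega E_n$. Let $E_\infty$ be the closed subalgebra generated by $E$, $D$ and $\psi(V)$, and let $\cM_\infty$ be the $C^*$-algebra generated by $\cE$, $D$ and $\psi(V)$. By Lemmas \ref{ultra} and \ref{harmless}, $x$ survives in $E_\infty$. By Lemma \ref{relations}, $t$ is central in $\cM_\infty$, so we may form the graded $\Gamma$-$C^*$-algebra
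\[
\cM=\cM_\infty/\{a\mid ta=0\}.
\]
Let $E_\pi\subset\cM$ be the closure of the image of $E_\infty$, and let $B_\pi\subset E_\pi$ be the closed subalgebra generated by $B$ and $\psi(V)$. We keep the same notation for elements and their images.

The coordinate of $\psi_n(v)$ at $h\in\Gamma$ is $\psi_n(hv)$, and the estimates of Lemma \ref{relations} are uniform. It follows that $\psi$ is a $\pi$-field in $B_\pi$, with
\begin{equation}\label{norm}
\|\psi(v)\|\leq2\|v\|_\pi.
\end{equation}
Moreover the elements
\[
z(v)=\tfrac12[D,\psi(v)]\in E_\pi
\]
are central in $\cM$. Indeed $z(v)$ commutes with $\cE$, with $D$ because $D^2$ is central, and with $\psi(w)$ and $\psi(w)^*$ by the third estimate. In an irreducible $*$-representation of $\cM$ we therefore have
\begin{equation}\label{zeta}
z(v)=\beta(\zeta,v)\quad\text{for all }v\in V,
\end{equation}
for some $\zeta\in V$. The norm of $\zeta$ is bounded by a constant depending only on $\pi$.

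Let $I$ be the closure of $tE_\infty$. The quotient map is injective on the closure of $t\cM_\infty$, so $I$ is an ideal of both $E_\infty$ and $E_\pi$. Represent $x$ by a finite sum $q=\sum q_gg\in M_{2k}\gt\cC(B)$ with $\|q^2-1\|<1/2$. Since $D$ anticommutes with $q$ and $e$, we can define
\[
y=[\,D+t^{1/2}q:D+t^{1/2}e\,]\in DK(\cC(I)).
\]
By naturality this class may be computed over $E_\infty$ or over $E_\pi$. By a \emph{polynomial} we shall mean an element of the algebra generated by $M_{2k}$, $C(\Sigma,B)$, $\psi(V)$ and $\Gamma$.

\begin{lemma}\label{detect}
The component of $y$ in $\sK(I)$ is non-zero. If $x$ does not survive in $B_\pi$ then, after stabilising, there is a piecewise linear path of odd polynomials $q_s$, $0\leq s\leq1$, from $q$ to $e$, with $\|q_s^2-1\|<1/2$ in $M_{2k}\gt\cC(B_\pi)$.
\end{lemma}

\begin{proof}
The near involutions $sD+(1-s^2D^2)^{1/2}q$ join $q$ to $D+t^{1/2}q$, and similarly for $e$. So the image of $y$ in $DK(\cC(E_\infty))$ equals the image of $x$, which is a non-zero element of $\sK(E_\infty)$. The second statement holds because the polynomials are dense.
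\end{proof}

\section{Clifford fields for quasi-tempered representations}\label{fields}

We now give two conditions under which $x$ survives in $B_\pi$. In both cases the idea is to contract $y$ along the path $D+t^{1/2}q_s$. The difficulty is that $D$ does not anticommute with $\psi$.

\subsection{The regular representation}

\begin{proposition}\label{regular}
The regular representation is inert.
\end{proposition}

\begin{proof}
Let $x\in\sK(B)$ be non-zero and apply Section \ref{mean} with $E=B$ and $\pi=\lambda$. As $\lambda$ is unitary we have $z(v)^*=z(\bar v)$. So the elements $z(v)$ generate a unital central $C^*$-subalgebra $C(Z)\subset E_\pi$, and (\ref{zeta}) identifies $Z$ with a weakly compact invariant subset of $V$. For $r\geq0$ the set $U_r=\{\zeta\in Z\mid\|\zeta\|>r\}$ is open and invariant. Let $I_r$ and $\cM_r$ be the closures of $C_0(U_r)I$ and $C_0(U_r)\cM$.

Suppose that $x$ does not survive in $B_\pi$, and take $q_s$ from Lemma \ref{detect}. Every term of $[D,q_s]$ contains a factor $z(v)\in C_0(U_0)$. Hence $D+t^{1/2}q_s$ is a path of near involutions modulo $\cC(I_0)$, and $y$ vanishes in $DK(\cC(I)/\cC(I_0))$. By half exactness $y$ comes from $DK(\cC(I_0))$. We will contradict Lemma \ref{detect} by showing that $\sK(I_0)=0$.

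Fix $r>0$ and put $r_1=1.01\,r$ and $Y=U_r\setminus U_{r_1}$. Let $J$ be the closure of the image of $I_r$ in the $C_0(Y)$-algebra $\cM_r/\cM_{r_1}$. We claim that
\[
0\to\cC(I_{r_1})\to\cC(I_r)\to\cC(J)\to0
\]
is exact. Let $\chi_i$ be an approximate unit for $C_0(U_{r_1})$. Since $\Gamma$ is exact, the image of $a\in\cC(I_r)$ has norm $\lim\|(1-\chi_i)a\|$. As $\chi_ia\in\cC(I_{r_1})$, this is the quotient norm, which proves the claim.

Next, $\Gamma$ acts properly on the second countable locally compact space $Y$. For $\zeta_0\in Y$, the neighbourhood $\{\zeta\in Y\mid\operatorname{Re}\ip{\zeta,\zeta_0}>r^2\}$ lies within distance $r/4$ of $\zeta_0$. If its translate by $g$ meets the corresponding neighbourhood of $\zeta_1$, then $\|g\zeta_0-\zeta_1\|\leq r/2$, and so $\operatorname{Re}\ip{g\zeta_0,\zeta_1}\geq r^2/2$. This holds for only finitely many $g$, because the coefficients of $\lambda$ vanish at infinity.

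As $X$ is convex, a cut-off function for $Y$ provides an equivariant continuous map $\theta\colon Y\to X$. We obtain an equivariant homotopy $h_s\colon\Sigma\times Y\to\Sigma$ from the projection to the constant map $\infty$: first move the $X$-coordinate linearly to $\theta(\zeta)$, then slide along the meridian. The formula $f\otimes a\mapsto(f\circ h_s)(1\otimes a)$ defines a homotopy of equivariant $*$-endomorphisms of $C(\Sigma,\cM_r/\cM_{r_1})$. It preserves $C(\Sigma,J)$ and joins the identity to evaluation at $\infty$. Hence $\sK(J)=0$.

It follows that $\sK(I_{r_1})\to\sK(I_r)$ is onto. Since $U_r$ is empty for large $r$, we get $\sK(I_r)=0$ for all $r>0$. Finally $I_0$ is the closure of the union of these ideals, so $\sK(I_0)=0$.
\end{proof}

\subsection{Transfer of fields}

For a linear map $P\colon V_\pi\to V_\sigma$ write ${}^gP=gPg^{-1}$. A \emph{truncation} of $V_\pi$ is an operator $u=u_0\oplus u_0'$, where $u_0$ is a positive finite rank contraction on $H_\pi$. Truncations are symmetric for $\beta$. By the existence of quasi-central approximate units \cite{Arveson}, there are truncations which tend strongly to $1$ and satisfy $\|{}^gu-u\|\to0$ for each $g$.

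\begin{definition}
A representation $\sigma$ \emph{dominates} $\pi$ if, for all finite sets $\Phi\subset\Gamma$ and $W\subset V_\pi$ and every $\epsilon>0$, there are a truncation $u$ of $V_\pi$ and a bounded finite rank map $P\colon V_\pi\to V_\sigma$ such that
\begin{gather*}
\|uw-w\|\leq\epsilon,\qquad\|{}^gu-u\|\leq\epsilon,\qquad\|{}^gP-P\|\leq\epsilon,\\
|\beta(Pv,Pv)-\beta(uv,uv)|\leq\epsilon\|v\|^2
\end{gather*}
for all $w\in W$, $g\in\Phi$ and $v\in V_\pi$.
\end{definition}

No bound is placed on $\|P\|$.

\begin{proposition}\label{transfer}
If an inert representation $\sigma$ dominates $\pi$, then $\pi$ is inert. Moreover the $\pi$-field can be chosen to satisfy \textup{(\ref{norm})}.
\end{proposition}

\begin{proof}
Given a non-zero $x\in\sK(B)$, choose $B\to E$ under which $x$ survives, with a $\sigma$-field $c$ in $E$. Apply Section \ref{mean} to $E$ and $\pi$. We must show that $x$ survives in $B_\pi$. Suppose not, and let $\Phi\subset\Gamma$ and $W\subset V$ be finite sets containing the group elements and vectors which occur in the path $q_s$ of Lemma \ref{detect}.

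For a finite rank map $P=\sum_j\beta(\,\cdot\,,v_j)w_j$ from $V$ to $V_\sigma$, put
\[
c[P]=\sum_jz(v_j)c(w_j)\in E_\pi.
\]
In an irreducible $*$-representation of $\cM$ this acts as $c(P\zeta)$, with $\zeta$ as in (\ref{zeta}). Hence it is well defined and $\|c[P]\|\leq C\|P\|$, where $C$ depends only on $\pi$ and $c$. Also $g\cdot c[P]=c[{}^gP]$. We define $\psi[T]$ in the same way for finite rank operators $T$ on $V$.

Take $u$ and $P$ as in the definition of domination. For $0\leq s\leq1$ put
\[
a_s=(1-s^2u^2)^{1/2},\qquad D(s)=D-\psi[1-a_s]+s\,c[P].
\]
This is a continuous path of odd elements of $E_\pi$ which starts at $D$ and graded commutes with $B$. We claim that as $\epsilon\to0$ the quantities
\begin{equation}\label{errors}
\|D(s)^2-D^2\|,\qquad\|g\cdot D(s)-D(s)\|,\qquad\|[D(1),\psi(w)]\|
\end{equation}
tend to zero, uniformly in $s$, for $g\in\Phi$ and $w\in W$.

Work in an irreducible $*$-representation of $\cM$. By (\ref{zeta}) the operator $D^\perp=D-\psi(\zeta)$ anticommutes with every $\psi(v)$. So
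\[
D(s)=D^\perp+\psi(a_s\zeta)+s\,c(P\zeta)
\]
is a sum of three anticommuting terms, and
\[
D(s)^2=D^2+s^2\bigl(\beta(P\zeta,P\zeta)-\beta(u\zeta,u\zeta)\bigr),\qquad
[D(1),\psi(w)]=2\beta(\zeta,a_1w).
\]
Since $\|a_1w\|^2\leq2\epsilon\|w\|$, this deals with the first and third quantities. For the second it suffices that $\|{}^ga_s-a_s\|\to0$ uniformly in $s$. This follows on approximating the function $(1-r^2)^{1/2}$ uniformly on $[0,1]$ by polynomials.

By the Leibniz rule, $[D(s),q]$ and $[D(1),q_s]$ are bounded by a fixed multiple of the quantities (\ref{errors}). No bound on $\|D(s)\|$ is needed here, because the polynomials $q_s$ were fixed before $\epsilon$. Now
\[
(D(s)+t^{1/2}q)^2=1+t(q^2-1)+(D(s)^2-D^2)+t^{1/2}[D(s),q],
\]
and there is a similar formula for $D(1)+t^{1/2}q_s$. So for small $\epsilon$ we have two homotopies of pairs of near involutions,
\[
\bigl(D(s)+t^{1/2}q,\ D(s)+t^{1/2}e\bigr)
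\quad\text{and}\quad
\bigl(D(1)+t^{1/2}q_s,\ D(1)+t^{1/2}e\bigr),
\]
whose entries agree modulo $M_{2k}\gt\cC(I)$. Together they join the pair defining $y$ to a pair with equal entries. Thus $y=0$, contrary to Lemma \ref{detect}.
\end{proof}

\subsection{The three closure rules}

\begin{theorem}\label{inert}
Every quasi-tempered representation of an exact group is inert.
\end{theorem}

\begin{proof}
In view of Proposition \ref{regular}, we check that the inert representations are closed under the rules of Definition \ref{tempered}.

(R1): Let $K$ be the invariant subspace. On $K\oplus K^\perp$ write $\pi(g)=\sigma(g)+\delta(g)$, where $\sigma$ is block diagonal and $\delta(g)$ is the block from $K^\perp$ to $K$. Then $\sigma$ is a direct sum of two inert representations, so it is inert. Let $A$ be multiplication by $\tau>0$ on $K$ and by $\tau^{-1}$ on $K^\perp$. We have
\[
\sigma(g)A-A\pi(g)=-\tau\delta(g),\qquad\pi(g)A^{-1}-A^{-1}\sigma(g)=\tau\delta(g).
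\]
Hence $\tilde A=A\oplus(A^{-1})'\colon V_\pi\to V_\sigma$ preserves $\beta$ and satisfies $\|{}^g\tilde A-\tilde A\|=O(\tau)$. First choose $\tau$ small, and then choose a truncation $u$, close to $1$ on $W$, with $\|\tilde A\|\,\|{}^gu-u\|$ small for $g\in\Phi$. The map $P=\tilde Au$ shows that $\sigma$ dominates $\pi$.

(R2): Passing to contragredients if necessary, we may assume that we have an injective intertwiner $A\colon H_\pi\to H_\sigma$. Choose a truncation $u=u_0\oplus u_0'$ satisfying the first two conditions for domination. Since $A'$ has dense range, there is a finite rank map $Q\colon H_\sigma\to H_\pi$ with $\|QA-u_0^2\|\leq\epsilon/4$. For $\tau>0$ and a second truncation $u_1\oplus u_1'$ put
\[
P(\xi,\eta)=(\tau^{-1}Au_1\xi,\ \tau Q'\eta).
\]
Choose $\tau$ so small that the second component and its translates have norm at most $\epsilon/4$. Then choose $u_1$ with $\|QAu_1-QA\|\leq\epsilon/4$, and so nearly invariant that $\|{}^gP-P\|\leq\epsilon$ for $g\in\Phi$. For $v=(\xi,\eta)$ we have
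\[
\beta(Pv,Pv)-\beta(uv,uv)=2\ip{\eta,(QAu_1-u_0^2)\xi},
\]
so $\sigma$ dominates $\pi$. In both cases Proposition \ref{transfer} shows that $\pi$ is inert.

(R3): Let $\pi$ be a limit of inert representations $\sigma_n$, and let $x\in\sK(B)$ be non-zero. Each $\sigma_n$ dominates itself, with $P=u$. By Proposition \ref{transfer}, $x$ survives in algebras $B_n$ with $\sigma_n$-fields $c_n$ satisfying $\|c_n(v)\|\leq2\|v\|_{\sigma_n}$. By Definition \ref{limit}, the formula
\[
c(\xi,\eta)=\bigl(c_n(S_n\xi,T_n\eta)\bigr)_n
\]
defines a $\pi$-field in $\prod_\omega B_n$. The class $x$ survives there by Lemma \ref{ultra}.
\end{proof}

Theorem \ref{inert}, Lemma \ref{trivial} and Proposition \ref{reduction} together give the result announced in the introduction.

\begin{maintheorem}
Every exact quasi-amenable group satisfies the Baum--Connes conjecture with coefficients.
\end{maintheorem}

\begin{remark}
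The untwisting of a non-unitary representation in Lemma \ref{harmless} uses the reduced norm. This is why the argument says nothing about full crossed products, and why it can apply to groups with property (T).
\end{remark}

\section{Extensions and measure equivalence}

We turn to Theorem \ref{class}, beginning with part (1). Exactness passes to subgroups, increasing unions and extensions \cite{KW}, and it is invariant under measure equivalence \cite{Oz2}. So only quasi-amenability needs attention.

We record two consequences of Definition \ref{tempered}. A countable direct sum of quasi-tempered representations with a common bound is quasi-tempered, as it is a limit of the finite partial sums. Secondly, suppose that unitary quasi-tempered representations $\sigma_n$ have unit vectors $\xi_n$ with $\|\sigma_n(g)\xi_n-\xi_n\|\to0$ for all $g$. Then the trivial representation is a limit of the $\sigma_n$, so the group is quasi-amenable.

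We use induction along a cocycle, as Cowling and Zimmer did for multipliers \cite{CZ}. Let $\Gamma$ act on a standard $\sigma$-finite measure space $Y$, preserving the measure, and let $\alpha\colon\Gamma\times Y\to\Lambda$ be a cocycle. A representation $\pi$ of $\Lambda$ gives a representation $\pi^\alpha$ of $\Gamma$ on $L^2(Y,H_\pi)$ by
\[
(\pi^\alpha(g)f)(gy)=\pi(\alpha(g,y))f(y).
\]

\begin{lemma}\label{induce}
If $\lambda_\Lambda^\alpha$ is quasi-tempered, then $\pi^\alpha$ is quasi-tempered for every quasi-tempered representation $\pi$ of $\Lambda$.
\end{lemma}

\begin{proof}
The construction preserves subrepresentations, quotients, and intertwiners which are injective or have dense range. It remains to consider limits. Let $S_n$ and $T_n$ act pointwise, and note that
\[
\|f\|^2_{\sigma^\alpha}\leq\int_Y\|f(y)\|_\sigma^2\,dy.
\]
This gives the uniform bounds in Definition \ref{limit}. The three convergence conditions follow by dominated convergence, since orbit norms are invariant.
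\end{proof}

\begin{proof}[Proof of Theorem \ref{class}(1)]
When $Y$ is a point, $\pi^\alpha$ is the pull-back of $\pi$ along a homomorphism. The regular representation restricts to a multiple of the regular representation of any subgroup. So subgroups of quasi-amenable groups are quasi-amenable.

When $Y=\Gamma/\Lambda$ for a subgroup $\Lambda$, we obtain ordinary induction, and $\lambda_\Lambda^\alpha=\lambda_\Gamma$. Hence $\ell^2(\Gamma/\Lambda)$ is quasi-tempered whenever $\Lambda$ is quasi-amenable. The observation on almost invariant vectors now deals with co-amenable subgroups and increasing unions. If $\Lambda$ is normal, then $\ell^2(\Gamma/\Lambda)$ is the pull-back of the regular representation of $\Gamma/\Lambda$. If this quotient is also quasi-amenable, Lemma \ref{induce} shows that $\Gamma$ is quasi-amenable.

Finally let $M$ be a measure equivalence coupling of $\Gamma$ with a quasi-amenable group $\Lambda$. Write $M=Y\times\Lambda$, where $Y$ has finite measure and $g(y,h)=(gy,\alpha(g,y)h)$. Then $\lambda_\Lambda^\alpha$ is the representation on $L^2(M)$. It is a multiple of $\lambda_\Gamma$ because $\Gamma$ has a fundamental domain. By Lemma \ref{induce} the representation on $L^2(Y)$ is quasi-tempered, and it contains the constants.
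\end{proof}

\section{Group actions on CAT(0) cube complexes}

In this section we prove part (2) of Theorem \ref{class}. The argument rests on the fact that quasi-temperedness propagates along holomorphic families.

\begin{lemma}\label{analytic}
Let $\pi_z$, $|z|<1$, be representations on a Hilbert space $H$. Suppose that each map $z\mapsto\pi_z(g)$ is holomorphic, and that $\sup_g\|\pi_z(g)\|$ is bounded on compact subsets of the disc. If $\pi_0$ is quasi-tempered then so is every $\pi_w$.
\end{lemma}

\begin{proof}
Choose $r$ with $|w|<r<1$. Let $\Pi$ be the representation on the $H$-valued Hardy space of the disc of radius $r$ given by $(\Pi(g)f)(z)=\pi_z(g)f(z)$. Let $\Pi_k$ be its quotient by the multiples of $z^k$. This is an iterated extension of copies of $\pi_0$, so it is quasi-tempered. The $\Pi_k$ have a common bound, so their direct sum is quasi-tempered too. The quotient maps, weighted by $2^{-k}$, give an injective intertwiner from $\Pi$ to this sum. Evaluation at $w$ is a surjective intertwiner from $\Pi$ to $\pi_w$. We conclude by applying (R2) twice.
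\end{proof}

\begin{proof}[Proof of Theorem \ref{class}(2)]
The group is exact by the theorem of Guentner and Niblo \cite{GN}. Since intervals are finite, we may pass to the convex hull of an orbit and assume that the vertex set is countable. Fix a vertex $o$. Guentner and Higson \cite{GH} construct a family $\pi_z$ on the $\ell^2$-space of the vertices which is holomorphic and bounded as in Lemma \ref{analytic}. Here $\pi_0$ is the permutation representation, $\pi_z$ is unitary for real $z$, and $\ip{\pi_z(g)\delta_o,\delta_o}=z^{d(o,go)}$.

Now $\pi_0$ is a direct sum of representations $\ell^2(\Gamma/\Lambda)$ with $\Lambda$ quasi-amenable. So every $\pi_z$ is quasi-tempered. As $z\to1$ along the real axis, $\delta_o$ becomes almost invariant.
\end{proof}

\begin{remark}
This applies to Sageev's cube complex \cite{Sageev} for an almost invariant subset, whenever there is a bound on the number of its translates which can pairwise cross.
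\end{remark}

\section{Multipliers and hyperbolic groups}

We now prove part (3) of Theorem \ref{class}. The Herz--Schur norm of a function $\phi$ on $\Gamma$ is the infimum of $\sup\|\xi\|\sup\|\eta\|$ over all Hilbert space factorisations $\phi(y^{-1}x)=\ip{\xi(x),\eta(y)}$. We call a sequence $\phi_n$ \emph{slowly varying} if $\phi_n(e)\to1$ and it has uniformly bounded factorisations $\xi_n,\eta_n$ with
\[
\sup_x\|\xi_n(xg)-\xi_n(x)\|\to0,\qquad\sup_y\|\eta_n(yg)-\eta_n(y)\|\to0
\]
for every $g\in\Gamma$. In this section $e$ denotes the identity of $\Gamma$.

The next proof renorms $\ell^2(\Gamma)$ by a property A kernel, a device which appears in \cite{JN}.

\begin{proposition}\label{slow}
Suppose that $\Gamma$ has a slowly varying sequence, each term of which is a Herz--Schur norm limit of finitely supported functions. Then $\Gamma\in\mathfrak Q$.
\end{proposition}

\begin{proof}
Adding short orthogonal vectors to the factorisations, we may assume that each $\phi_n$ is finitely supported. Then $\Gamma$ is weakly amenable, hence exact \cite{HKr}. By \cite{Oz1} there are unit vectors $\kappa_n(x)$ in a Hilbert space such that $k_n(x,y)=\ip{\kappa_n(x),\kappa_n(y)}$ vanishes for $y^{-1}x$ outside a finite set, and is as close to $1$ as we wish for $y^{-1}x$ in a prescribed finite set. We arrange that $\sup_x\|\kappa_n(xg)-\kappa_n(x)\|\to0$ for each $g$, and that
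\[
r_n(x,y)=\phi_n(y^{-1}x)(1-k_n(x,y))
\]
satisfies $\|r_n(\,\cdot\,,y)\|_2\leq n^{-2}$ for all $y$. Define a Hilbert norm on $\ell^2(\Gamma)$ by
\[
\|f\|_{(n)}^2=\Bigl\|\sum_xf(x)\,\xi_n(x)\otimes\kappa_n(x)\Bigr\|^2+n^{-2}\|f\|_2^2.
\]
The Gram matrix of the first term has bounded entries and finite propagation, so this norm is equivalent to the usual one. Let $\sigma_n$ be the regular representation with the new norm. It is quasi-tempered by (R2).

Put $S_n1=\delta_e$ and let $T_n1$ be the functional $f\mapsto\sum_xf(x)\phi_n(x)$. The translates of $S_n1$ are the vectors $\delta_x$. These are uniformly bounded, and $\sup_x\|\delta_{xg}-\delta_x\|_{(n)}\to0$. The translate of $T_n1$ by $y$ is
\[
f\mapsto\Bigl\langle\sum_xf(x)\,\xi_n(x)\otimes\kappa_n(x),\ \eta_n(y)\otimes\kappa_n(y)\Bigr\rangle+\sum_xf(x)r_n(x,y),
\]
and the last term has dual norm at most $1/n$. So the corresponding estimates hold for $T_n1$. Since $\ip{T_n1,S_n1}=\phi_n(e)\to1$, the trivial representation is a limit of the $\sigma_n$.
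\end{proof}

\subsection{Weak amenability}

If $\Gamma$ has Cowling--Haagerup constant $1$, there are finitely supported $\phi_n\to1$ with $\xi_n$ and $\eta_n$ in the unit ball. Then $\xi_n(xg)-\eta_n(x)\to0$ uniformly in $x$, for every $g$. Hence the sequence is slowly varying and $\Gamma\in\mathfrak Q$.

The group $\Gamma$ is \emph{$M_4$-weakly amenable} if there are finitely supported $\phi_n$, tending pointwise to $1$, of the form
\[
\phi_n(g_1g_2g_3g_4)=a_n^1(g_1)a_n^2(g_2)a_n^3(g_3)a_n^4(g_4).
\]
Here $a_n^4$ takes values in a Hilbert space, $a_n^3$ and $a_n^2$ are operators between Hilbert spaces, $a_n^1$ takes values in the functionals, and all are bounded by one constant $C$.

\begin{proposition}
Every $M_4$-weakly amenable group lies in $\mathfrak Q$.
\end{proposition}

\begin{proof}
Project the vectors $a_n^3(x)a_n^4(h)$ onto the closed span of the vectors $(a_n^1(g_1)a_n^2(g_2))^*$. The result depends only on $xh$, and we call it $\xi_n(xh)$. Projecting the second family onto the closed span of the $\xi_n(x)$ similarly gives $\eta_n$, with $\phi_n(y^{-1}x)=\ip{\xi_n(x),\eta_n(y)}$.

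Along a subsequence, $|f|=\lim_n\|\sum_hf(h)a_n^4(h)\|$ defines a Hilbert seminorm on $\C\Gamma$. Replacing $x$ by $xg$ shows that
\begin{equation}\label{dominate}
\limsup_n\,\sup_x\Bigl\|\sum_hf(h)\xi_n(xh)\Bigr\|\leq C\inf_{g\in\Gamma}|gf|.
\end{equation}
Let $b$ be the infimum of $\sup_g|g\nu|^2$ over finitely supported probability measures $\nu$, and choose $\nu$ for which this supremum is at most $b+\epsilon$. Given $s\in\Gamma$, there is $g$ with $|g(\nu+s\nu)/2|^2\geq b-\epsilon$. The parallelogram law gives $|g(s\nu-\nu)|^2\leq8\epsilon$. By (\ref{dominate}), the averages $\tilde\xi_n(x)=\sum_h\nu(h)\xi_n(xh)$ satisfy
\[
\limsup_n\,\sup_x\|\tilde\xi_n(xs)-\tilde\xi_n(x)\|\leq C(8\epsilon)^{1/2}.
\]
We average $\eta_n$ in the same way. The averaged vectors factorise a fixed convex combination of two-sided translates of $\phi_n$, which is finitely supported and tends to $1$. Letting $\epsilon\to0$ slowly, we can apply Proposition \ref{slow}.
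\end{proof}

Connected rank one simple Lie groups with finite centre are $M_d$-weakly amenable for every $d$, by \cite{Vergara2}. Taking products of the multipliers and restricting them, we see that the discrete subgroups of finite products of such groups lie in $\mathfrak Q$.

\subsection{Hyperbolic groups}

We recall Ozawa's construction \cite{Oz3}. Consider a $\delta$-hyperbolic graph of bounded degree, with a geodesic ray $p_x$ from each vertex $x$, such that any two of these rays eventually coincide. Let $T(x,k)$ be the set of vertices within $100\delta$ of $p_x$ whose distance from $x$ is $k-1$ or $k$. There are a constant $C$, depending only on $\delta$ and the degree, and vectors $\eta_k^\pm(x)$, $k\geq0$, of norm at most $C$, with the following properties.
\begin{enumerate}
\item The vector $\eta_k^\pm(x)$ is a fixed function of the list $(T(x,k+i))_{|i|\leq C}$.
\item We have $\eta_k^\pm(x)\perp\eta_j^\pm(x)$ whenever $|k-j|\geq2$.
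\item The sum $\sum_{k=0}^n\ip{\eta_k^+(x),\eta_{n-k}^-(y)}$ is $1$ if $d(x,y)\leq n$ and is $0$ otherwise.
\end{enumerate}
Hence for $0<r<1$ the vectors
\[
\zeta_r^\pm(x)=(1-r)^{1/2}\sum_kr^k\eta_k^\pm(x)
\]
are uniformly bounded, and $\ip{\zeta_r^+(x),\zeta_r^-(y)}=r^{d(x,y)}$.

For the word metric these vectors need not vary slowly. We remedy this with a random metric, using the coalescence of geodesics in first passage percolation; compare \cite{BM}.

\begin{proposition}
Every hyperbolic group lies in $\mathfrak Q$.
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is infinite. Subdivide each edge of a Cayley graph into two, independently with probability $1/2$. Let $d$ be the original metric and $\tilde d$ the resulting random metric. As $d\leq\tilde d\leq2d$, these graphs are all $\delta$-hyperbolic for one $\delta$.

Fix a boundary point and an enumeration of the vertices and edge midpoints. Let $b$ be the Busemann function of the lexicographically first $\tilde d$-geodesic ray from $e$ to this point. Define $p_x$ by starting at $x$ and always moving to the first neighbour at which $b$ drops by $1$. These are $\tilde d$-geodesic rays to the chosen point, and two of them which meet coincide from then on. For $x\in\Gamma$ fix also a $d$-geodesic ray $\gamma_x$ from $x$ to the same point.

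Let $s$ be a generator. By stability of quasi-geodesics there is an integer $R\geq1$, independent of all choices, with the following property. If $w$ is within $100\delta$ of $p_x\cup p_{xs}$, then every $\tilde d$-geodesic from $x$ or $xs$ to $w$ contains an element of $\Gamma$ within $d$-distance $R$ of $\gamma_x(i)$, for each $i\leq d(x,w)-R$.

Call a segment $J$ of $\gamma_x$ of length $60R$ a \emph{highway} if none of its edges is subdivided, while all other edges within $15R$ of $J$ are. We claim that a $\tilde d$-geodesic which comes within $R$ of every vertex of a highway passes through its midpoint.

To see this, let $J_1$ be the initial or final part of $J$ of length $10R$. Take the subpath of the geodesic between points within $R$ of the two ends of $J_1$. Its $\tilde d$-length is at most $14R$, so it stays within $15R$ of $J_1$. If it avoided $J$, its $\tilde d$-length would be at least $2(10R-2R)=16R$. So the geodesic meets $J$ on both sides of the midpoint. Between these two points it can use only unsubdivided edges, and therefore it follows $J$. This proves the claim.

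At widely spaced positions on $\gamma_x$, highways occur independently with probability bounded below. So the distance to the first one has bounded mean, uniformly in $x$. The rays $p_x$ and $p_{xs}$ pass through its midpoint and then coincide. In particular, almost surely any two of the rays eventually coincide, and Ozawa's construction applies. For all sufficiently distant $w$ as above, the geodesics from $x$ and from $xs$ to $w$ pass through the same midpoint. It follows that there are random integers $j$ and $k_0$ with
\[
T(xs,k+j)=T(x,k)\quad\text{for all }k\geq k_0,
\]
where $|j|\leq2$ and the mean of $k_0$ is bounded independently of $x$. By properties (1) and (2), for $r\geq1/2$ we have
\[
\|\zeta_r^\pm(xs)-\zeta_r^\pm(x)\|^2\leq C_1(1-r)(k_0+1)
\]
with $C_1$ a constant.

The law of $\tilde d$ is invariant, so $\phi_r(y^{-1}x)=\mathbb E\,r^{\tilde d(x,y)}$ defines a function on $\Gamma$. Regard the $\zeta_r^\pm(x)$ as vectors in the $L^2$-space of the probability measure. They factorise $\phi_r$, and the last estimate shows that $\phi_r$ is slowly varying as $r\to1$. By property (3), the function $g\mapsto\mathbb P(\tilde d(e,g)=n)$ has Herz--Schur norm at most $2C^2(n+1)$, and it is finitely supported. So $\phi_r$ is a norm limit of finitely supported functions, and Proposition \ref{slow} applies.
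\end{proof}

\appendix

\section{The approximation property}\label{AP}

For $c\geq1$ let $B_c(\Gamma)$ be the space of coefficients $g\mapsto\ip{\eta,\sigma(g)\xi}$ of representations bounded by $c$, normed by the infimum of $\|\xi\|\|\eta\|$. It is the dual of a completion of $\C\Gamma$, and on bounded sets its weak$^*$ topology is that of pointwise convergence; see \cite{Vergara1}. We say that $\Gamma$ has the \emph{approximation property with respect to uniformly bounded representations} if, for some $c$, the constant function $1$ is in the weak$^*$ closure of $\C\Gamma$ in $B_c(\Gamma)$. No bound is required on the approximating functions. The following proposition gives part (4) of Theorem \ref{class}.

\begin{proposition}
The coefficients of quasi-tempered representations which lie in $B_c(\Gamma)$ form a weak$^*$ closed subspace. If it contains $1$, then $\Gamma$ is quasi-amenable.
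\end{proposition}

\begin{proof}
Suppose that $\phi=\ip{\eta,\sigma(\cdot)\xi}=\ip{\eta_1,\pi(\cdot)\xi_1}$, where $\sigma$ is bounded by $c$ and $\pi$ is quasi-tempered. Passing to a subquotient, we may assume that $\xi$ and $\eta$ are cyclic for $\sigma$ and $\sigma'$. Let $\tau$ be the subrepresentation of $\pi\oplus\sigma$ generated by $(\xi_1,\xi)$. All translates of $(\eta_1,-\eta)$ vanish on $H_\tau$, so the projection $H_\tau\to H_\pi$ is injective. The projection $H_\tau\to H_\sigma$ has dense range. By (R2), $\sigma$ is quasi-tempered. Taking $\phi=1$ proves the second statement.

For the first, by the Krein--Smulian theorem it is enough to consider a bounded sequence $\phi_n$ in the subspace which converges pointwise to $\phi$. By the previous paragraph, $\phi_n=\ip{\eta_n,\sigma_n(\cdot)\xi_n}$ with $\xi_n,\eta_n$ bounded and $\sigma_n$ quasi-tempered and bounded by $c$. Then $\phi$ is a coefficient of the ultraproduct $\sigma$ of the $\sigma_n$.

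Identify functionals with vectors by the Riesz theorem. Let $H_0$ be the linear span of the images of $(\xi_n)$ and $(\eta_n)$ under all products of the operators $\sigma(g)$ and $\sigma(g)^*$, and let $\pi$ be the restriction of $\sigma$ to the closure of $H_0$. Lift $H_0$ linearly to bounded sequences, and write it as an increasing union of finite dimensional subspaces $H_k$. Let $S_k$ be the orthogonal projection onto $H_k$ followed by the $n_k$-th coordinate of the lift, and let $T_k$ be the corresponding map of duals.

We can choose $n_k$ so that, with error at most $1/k$, this coordinate is isometric on $H_k$ and the lift intertwines $\sigma(g)$ and $\sigma(g)^*$ on $H_k$ for the first $k$ elements $g$ of $\Gamma$. Then $\pi$ is a limit of the $\sigma_{n_k}$. So $\phi$ is a coefficient of a quasi-tempered representation.
\end{proof}

\end{document}
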